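\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\def\e{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}
\title[Exact Rates of Wavepacket Spreading]{Scaling of Solutions and Exact Rates of Wavepacket Spreading}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For discrete one-dimensional Schr\"odinger operators, we improve the dynamical lower bound that Damanik and Tcheremchantsev derived from scaling estimates for solutions. When the solutions obey a doubling condition, we determine all moments of the position operator up to constant factors, without averaging in time. This applies to Sturmian potentials with bounded partial quotients, at every coupling and phase. We prove Pi\'echon's formula for the phase-averaged transport exponents for almost every frequency, and we express the exponents of the Fibonacci Hamiltonian through the pressure of the trace map.
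\end{abstract}

\maketitle

\section{Introduction}

Let
$$
[H\psi](n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)
$$
act on $\ell^2(\Z)$, or on $\ell^2(\Z_+)$ with a Dirichlet boundary condition. Denote its spectrum by $\Sigma$ and the spectral measure of $\delta_1$ by $\mu$. We study the spreading of $\psi_t=e^{-itH}\delta_1$ through the moments
$$
\M_p(t)=\sum_n(1+|n|)^p|\psi_t(n)|^2,\qquad p>0.
$$
Put $\langle f\rangle(T)=\frac2T\int_0^\infty e^{-2t/T}f(t)\,dt$ and $a(n,T)=\langle|\psi_t(n)|^2\rangle(T)$. The growth exponents $\beta^-(p)$ and $\beta^+(p)$ are the lower and upper limits of $\log\langle\M_p\rangle(T)/\log T$ as $T\to\infty$.

A fruitful way to estimate them is through the solutions of
\begin{equation}\label{eve}
u(n+1)+u(n-1)+V(n)u(n)=Eu(n).
\end{equation}
Call $u$ normalized if $|u(0)|^2+|u(1)|^2=1$. Let $\|u\|_L^2=\sum_{n=1}^L|u(n)|^2$, interpolated linearly for real $L$. Damanik and Tcheremchantsev \cite{DT1} considered a Borel set $A$ with $\mu(A)>0$ such that, for all $E\in A$ and all normalized solutions,
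\begin{itemize}
\item[(a)] $\|u\|_L^2\le CL^{2\alpha+1}$ for $L\ge1$;
\item[(b)] $\|u\|_L^2\ge(1+\gamma)\|u\|_{kL}^2$ for $L\ge L_0$, where $0<k,\gamma<1$.
\end{itemize}
These imply $\|u\|_L\ge DL^\kappa$ with some $D>0$ and $0<\kappa\le1/2$. The main result of \cite{DT1} is
\begin{equation}\label{old}
\beta^-(p)\ge\begin{cases}\frac{p(p+2\kappa)}{(p+1)(\alpha+\kappa+1/2)}&p\le2\alpha+1,\\ \frac p{\alpha+1}&p>2\alpha+1,\end{cases}
\end{equation}
and its main application is to Sturmian potentials with bounded partial quotients.

Later work on these potentials produced upper bounds \cite{DT2,DT3}, which in \cite{DT3} need no time average. For the Fibonacci Hamiltonian it culminated in a formula of Damanik, Gorodetski, and Yessen \cite{DGY} for $\lim_{p\to\infty}\beta^\pm(p)/p$. Other frequencies are treated at large coupling in \cite{CY,DGLQ}. To our knowledge, $\beta^\pm(p)$ has not been determined for any finite $p$, and the known lower bounds all rest on time averages. Our aim is to fill both gaps.

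We begin with the general bound.

\begin{theorem}\label{general}
Assume {\rm(a)}, {\rm(b)}, and $\mu(A)>0$. If $H$ acts on $\ell^2(\Z)$, assume {\rm(a)} and {\rm(b)} also for the reflected potential $V(1-n)$. Then there is $c>0$ such that, for large $T$,
$$
\sum_{|n|\ge cT^{1/(\alpha+1)}}a(n,T)\ge\frac{\mu(A)}8.
$$
In particular, $\beta^-(p)\ge p/(\alpha+1)$ for every $p>0$.
\end{theorem}

\noindent\textit{Remarks.} (i) This is strictly better than \eqref{old} when $p<2\alpha+1$ and $\kappa<1/2$, and it agrees with \eqref{old} otherwise.\\[1mm]
(ii) On the whole line, \eqref{old} needs (a) and (b) on one side only. We do not improve it under that weaker assumption. Nor do we claim that $1/(\alpha+1)$ is the best possible function of $\alpha$.

\medskip

Exact results require a length scale that depends on the energy. For a finite interval $I\subset\Z$, let $\|u\|_I^2=\sum_{n\in I}|u(n)|^2$. Given two solutions $u_1,u_2$ of \eqref{eve} with Wronskian one, set
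$$
w_I(E)^2=\|u_1\|_I^2\|u_2\|_I^2-|\langle u_1,u_2\rangle_I|^2 .
$$
This does not depend on the choice of $u_1,u_2$. Let $\Lambda_L=\{1-L,\dots,L\}$, $w_L=w_{\Lambda_L}$, and
$$
L(E,t)=\max\{L\in\Z_+:w_L(E)\le t\},\qquad t\ge1.
$$
This is a two-sided form of the length scale of Jitomirskaya and Last \cite{JL}, as modified by Killip, Kiselev, and Last \cite{KKL}. We use the following doubling condition:
\begin{itemize}
\item[(D)] There is $C_0$ such that $\|u\|_I\le C_0\|u\|_{I'}$ for every $E\in\Sigma$, every solution $u$ of \eqref{eve}, and all adjacent intervals $I,I'$ with $|I|=|I'|\ge2$.
\end{itemize}
We write $f\lesssim g$ if $f\le Cg$ with $C$ independent of time, energy, and phase, and $f\asymp g$ if $f\lesssim g\lesssim f$.

\begin{theorem}\label{exact}
Let $H$ act on $\ell^2(\Z)$, with $V$ bounded, and assume {\rm(D)}. Then, for every $p>0$,
$$
\M_p(t)\asymp\langle\M_p\rangle(t)\asymp\int L(E,t)^p\,d\mu(E),\qquad t\ge1.
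$$
\end{theorem}

We apply this to the operators $H_\theta$ on $\ell^2(\Z)$ with potentials
$$
V_\theta(n)=\lambda\chi_{[1-\omega,1)}(n\omega+\theta\bmod1),
$$
where $\lambda>0$, $\theta\in[0,1)$, and $\omega\in(0,1)$ is irrational. Let $a_n$ be the partial quotients of $\omega$ and $q_n$ the denominators of its convergents. One says that $\omega$ is of Roth type if $\log q_{n+1}/\log q_n\to1$. Almost every $\omega$ has this property.

The spectrum does not depend on $\theta$. Let $\nu=\int_0^1\mu_\theta\,d\theta$ be the density of states measure, and put $\Delta(E,\e)=(E-\e,E+\e)$. The generalized dimensions $D^\pm_\nu(q)$, $q<1$, are the upper and lower limits of
$$
\frac1{(1-q)\log t}\,\log\int\nu(\Delta(E,1/t))^{q-1}\,d\nu(E)
$$
as $t\to\infty$. Let $\bar\beta^\pm(p)$ be the growth exponents of $\int_0^1\langle\M_p^\theta\rangle(T)\,d\theta$.

\begin{theorem}\label{sturm}
Let $\lambda>0$ and $p>0$.\\
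{\rm(i)} If $\omega$ has bounded partial quotients, then {\rm(D)} holds, and for all $\theta$ and $t\ge1$,
$$
\M_p^\theta(t)\asymp\int\nu(\Delta(E,1/t))^{-p}\,d\mu_\theta(E).
$$
{\rm(ii)} If $\omega$ is of Roth type, then $\bar\beta^\pm(p)=p\,D^\pm_\nu(1-p)$.
\end{theorem}

Part (i) replaces the Sturmian lower bound of \cite{DT1} by a two-sided estimate at each time. The identity in (ii) was proposed by Pi\'echon \cite{P} for the Fibonacci and Harper models, on heuristic and numerical grounds. Mantica \cite{M} found it for Jacobi matrices associated with Julia sets; see \cite{BS,GS} for rigorous results on those. For the critical Harper model, Bellissard, Guarneri, and Schulz-Baldes \cite{BGS} proved the inequality ``$\ge$'' for $p<1$, and they point out that their method does not apply to the Fibonacci model. We do not treat frequencies that are not of Roth type.

In the Fibonacci case, $\omega=1/\varphi$ with $\varphi=(1+\sqrt5)/2$, the exponents can be computed. The trace map $\T(x,y,z)=(2xy-z,x,y)$ preserves the surface
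$$
\mathcal S=\{x^2+y^2+z^2-2xyz=1+\lambda^2/4\},
$$
and its bounded orbits on $\mathcal S$ form a hyperbolic set $\Omega$. Let $\Phi=-\log\|D\T|_{E^u}\|$. Write $P$ and $P_2$ for the topological pressures of $\T|_\Omega$ and $\T^2|_\Omega$. Let $\Psi$ be the explicit real-analytic function on $\mathcal S$ defined in \eqref{Psi} below.

\begin{theorem}\label{fib}
Let $\omega=1/\varphi$, $\lambda>0$, and $p>0$. Then, for $t\ge1$,
$$
\int_0^1\M_p^\theta(t)\,d\theta\asymp t^{\bar\beta(p)}\qquad\text{and}\qquad\M_p^0(t)\asymp t^{\beta_0(p)},
$$
where $\bar\beta=\bar\beta(p)$ and $\beta_0=\beta_0(p)$ are the unique solutions of
$$
P(\bar\beta\,\Phi)=(1-p)\log\varphi,\qquad P_2\big((1+\beta_0)(\Phi+\Phi\circ\T)+\Psi\big)=-2p\log\varphi .
$$
\end{theorem}

\noindent\textit{Remarks.} (i) The phase $\theta=0$ is the one in Theorem~4 of \cite{DT1}. For a general phase we have Theorem~\ref{sturm}(i), but we do not claim that $\beta^-=\beta^+$.\\[1mm]
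(ii) The properties of $s\mapsto P(s\Phi)$ given in \cite[Section~1]{DGY} show that $\bar\beta$ is real-analytic and strictly convex, with
$$
\lim_{p\to0}\bar\beta(p)/p=\dim_H\nu,\qquad\bar\beta(1)=\dim_H\Sigma .
$$
Hence $\bar\beta(p)>p\dim_H\nu$. This answers a question of Damanik and Gorodetski \cite[Section~1, Remark~(j)]{DG}. The limit of $\bar\beta(p)/p$ as $p\to\infty$ is the exponent found in \cite{DGY}.

\medskip

Section~\ref{sgen} collects lemmas on solutions and proves Theorem~\ref{general}. Section~\ref{smeas} estimates spectral measures under (D). Sections~\ref{sup} and \ref{slow} prove the two halves of Theorem~\ref{exact}, and Sections~\ref{ssturm} and \ref{sfib} prove Theorems~\ref{sturm} and \ref{fib}.

\section{Proof of Theorem~\ref{general}}\label{sgen}

Write $R(z)=(H-z)^{-1}$. We allow a complex energy $z$ in \eqref{eve} and in $w_I$. Let
$$
K(n,m)=u_1(n)u_2(m)-u_2(n)u_1(m),\qquad K(m+1,m)=1 .
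$$
Lagrange's identity gives
\begin{equation}\label{lagr}
w_I(z)^2=\sum_{m,n\in I,\ m<n}|K(n,m)|^2 .
\end{equation}
Thus $w_I^2$ is increasing and superadditive in $I$, and $w_I^2\ge|I|-1$.

As in \cite{JL,KKL}, let $\K_zg$ be the sequence $v$ with $(H-z)v=g$ and $v(0)=v(1)=0$. Its value is $\sum_{0<m<n}K(n,m)g(m)$ for $n\ge1$, and $-\sum_{n<m\le0}K(n,m)g(m)$ for $n\le0$. By \eqref{lagr},
\begin{equation}\label{HS}
\|\K_zg\|_I\le w_I(z)\|g\|_I\qquad\text{if }I\text{ meets }\{0,1\}.
\end{equation}

\begin{lemma}\label{pert}
Suppose $|z-E|\,w_I(E)\le1/2$. Then $\frac49w_I(E)\le w_I(z)\le4w_I(E)$. If $I$ meets $\{0,1\}$, and $u,v$ are solutions at $E,z$ that agree at $0$ and $1$, then $\frac12\|v\|_I\le\|u\|_I\le\frac32\|v\|_I$.
\end{lemma}

\begin{proof}
The second claim follows from $v-u=(z-E)\K_Ev$ and \eqref{HS}. For the first, translate $I$ and take determinants, noting that $v\mapsto u$ preserves Wronskians.
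\end{proof}

The next lemma truncates a solution at the cost $1/w_I$. This will take the place of a smooth cutoff, whose cost $1/|I|$ would be too large.

\begin{lemma}\label{cut}
Suppose $|I|\ge2$ and $(H-z)v=0$ on $I$. There is a sequence $\tilde v$ such that $\tilde v=v$ and $(H-z)\tilde v=(H-z)v$ to the left of $I$, both $\tilde v$ and $(H-z)\tilde v$ vanish to the right of $I$, and
$$
\|\tilde v\|_I\le2\|v\|_I,\qquad\|(H-z)\tilde v\|_I\le\|v\|_I/w_I(z).
$$
The same holds with left and right exchanged.
\end{lemma}

\begin{proof}
Translate so that $I=[1,\ell]$. On $[0,\ell+1]$, $v$ agrees with a solution $u_1$, which we may assume to be nonzero. Choose $u_2$ with Wronskian one and $\langle u_1,u_2\rangle_I=0$, so that $w_I=\|u_1\|_I\|u_2\|_I$. Put $g=-\chi_I\overline{u_2}/\|u_2\|_I^2$. Then $\|g\|=\|v\|_I/w_I$. Moreover, $\K_zg$ vanishes for $n\le1$ and equals $-u_1$ for $n\ge\ell$. Let $\tilde v=v+\K_zg$ for $n\le\ell$ and $\tilde v=0$ for $n>\ell$, and use \eqref{HS}.
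\end{proof}

The following whole-line lemma is needed in later sections. Let $\V=\operatorname{span}\{\delta_0,\delta_1\}$.

\begin{lemma}\label{div}
Let $E\in\R$, and let $I$ meet $\{0,1\}$, with $|I|\ge2$.\\
{\rm(i)} Every $f$ supported in $I$ can be written as $f=\xi+(H-E)\K_E^*f$. Here $\xi\in\V$ is determined by $\langle\xi,u\rangle=\langle f,u\rangle$ for all solutions $u$ at $E$, the vector $\K_E^*f$ is supported in $I$, and $\|\K_E^*f\|\le w_I(E)\|f\|$.\\
{\rm(ii)} If $w_I(E)\le1/\e$, $|z-E|\le3\e$, and $\dist(z,\Sigma)\ge\e$, then for $\xi\in\V$,
$$
\e\|R(z)\xi\|\le5\sup_u|\langle\xi,u\rangle|/\|u\|_I,
$$
the supremum being over the nonzero solutions at $E$.
\end{lemma}

\begin{proof}
Any sequence $y$ equals $u+\K_E(H-E)y$, where $u$ is the solution that agrees with $y$ at $0$ and $1$. Pairing with $f$ and using \eqref{HS} gives (i).

For (ii), the Riesz lemma provides $f$ supported in $I$ that induces the same functional on solutions as $\xi$, and whose norm is the supremum. Apply $R(z)$ to the identity in (i), and use $\|R(z)\|\le1/\e$ and $\|(H-E)R(z)\|\le4$.
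\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
In the half-line case, read $\Lambda_L$ as $[1,L]$ and ignore the left side. By taking real and imaginary parts, (b) extends to complex solutions. Iterating it, we find $\sigma>0$ such that, for large $L$ and $L'=\lfloor\sigma L\rfloor$,
\begin{equation}\label{iter}
\|u\|^2_{[1,L']}\le\tfrac1{18}\|u\|^2_{[1,L]},\qquad\|u\|^2_{[1-L',0]}\le\tfrac1{18}\|u\|^2_{[1-L,0]}
\end{equation}
for all solutions with $E\in A$. Let $\e=1/T$, and let $A'$ be the set of $E\in A$ for which $w_{[1,L]}(E)$ and $w_{[1-L,0]}(E)$ are at most $T/3$.

Take $E\in A'$, $|E'-E|<\e$, $z=E'+i\e$, and $v=R(z)\delta_1$. On each of the sets $n\ge1$ and $n\le0$, $v$ agrees with a solution at $z$. Lemma~\ref{pert} and \eqref{iter} give
$$
\|v\|^2_{\Lambda_{L'}}\le4\cdot\tfrac1{18}\cdot\tfrac94\|v\|^2_{\Lambda_L}\le\tfrac12\|v\|^2 .
$$
Recall the Parseval formula $a(n,T)=\frac\e\pi\int|[R(E'+i\e)\delta_1](n)|^2\,dE'$. Integrating over the $\e$-neighborhood $A'_\e$ of $A'$, we obtain
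\begin{equation}\label{outside}
\sum_{n\notin\Lambda_{L'}}a(n,T)\ge\frac1{2\pi}\int_{A'_\e}\int\frac{\e\,d\mu(x)}{(x-E')^2+\e^2}\,dE'\ge\frac{\mu(A')}4 .
\end{equation}

It remains to choose $L$. Let $m_L(E)$ be the minimum of $\|u\|^2_{\Lambda_L}$ over normalized solutions. The eigenfunction expansion gives $\int m_L\,d\mu\le2L$. Indeed, on the line, $\int\tr(Q_L\,d\boldsymbol\mu)=\sum_{n\in\Lambda_L}\|\delta_n\|^2$, where $Q_L$ is the Gram matrix of the standard solutions and $\boldsymbol\mu$ is the $2\times2$ spectral matrix; also $\mu\le\tr\boldsymbol\mu$. On the half-line, use the Dirichlet solution.

Hence $m_L\le4L/\mu(A)$ on a subset of $A$ of measure at least $\mu(A)/2$. Since $w_L^2$ is the product of the minimum and the maximum of $\|u\|_{\Lambda_L}^2$, (a) yields $w_L^2\le8CL^{2\alpha+2}/\mu(A)$ there. So $\mu(A')\ge\mu(A)/2$ for $L=\lfloor c'T^{1/(\alpha+1)}\rfloor$ with $c'$ small, and \eqref{outside} completes the proof.
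\end{proof}

\section{Spectral Measures Under the Doubling Condition}\label{smeas}

In this section we assume (D), take $E\in\Sigma$, and write $\e=1/t$.

Tripling an interval multiplies $\|u\|^2_I$ by at most $1+2C_0^2$. Adjoining a neighbor of equal length multiplies it by at least $1+C_0^{-2}$. Hence there are $0<\eta\le\zeta$ such that, for $I\subset J$ with $|I|\ge2$,
\begin{equation}\label{scal}
\Big(\frac{|J|}{|I|}\Big)^\eta\lesssim\frac{\|u\|_J^2}{\|u\|_I^2}\lesssim\Big(\frac{|J|}{|I|}\Big)^\zeta,\qquad
\Big(\frac{|J|}{|I|}\Big)^\eta\lesssim\frac{w_J}{w_I}\lesssim\Big(\frac{|J|}{|I|}\Big)^\zeta .
\end{equation}
The second pair of bounds follows from the first by taking determinants. In particular, $w_{L(E,t)}(E)\asymp t$, and
\begin{equation}\label{Lscal}
s^{-1/\zeta}\lesssim L(E,t/s)/L(E,t)\lesssim s^{-1/\eta},\qquad0<s\le1.
\end{equation}
Lemma~\ref{pert}, applied on $\Lambda_{L(E,t/2)}$, shows that $L(E',t)\asymp L(E,t)$ for $E'\in\Sigma\cap\Delta(E,\e)$.

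For $\xi\in\V$, define
$$
|\xi|_{E,t}=\sup_u|\langle\xi,u\rangle|/\|u\|_{\Lambda_{L(E,t)}},
$$
where $u$ runs over the nonzero solutions at $E$. With $\tau=\eta/(2\zeta)$, we claim that
\begin{equation}\label{dual}
s^{1-\tau}|\xi|_{E,t}\lesssim|\xi|_{E,t/s}\lesssim s^\tau|\xi|_{E,t},\qquad0<s\le1.
\end{equation}
To see this, consider the two eigenvalues of the form $\|u\|^2_{\Lambda_{L(E,t/s)}}$ relative to $\|u\|^2_{\Lambda_{L(E,t)}}$. Their product is $\asymp s^{-2}$. The smaller one is $\gtrsim s^{-2\tau}$ by \eqref{scal} and \eqref{Lscal}, so the larger one is $\lesssim s^{-2+2\tau}$.

\begin{prop}\label{meas}
For $\xi\in\V$ and $t\ge1$, we have $\|\chi_{\Delta(E,\e)}(H)\xi\|\asymp|\xi|_{E,t}$.
\end{prop}

\begin{proof}
Write $\Delta=\Delta(E,\e)$. By the spectral theorem and Lemma~\ref{div}(ii),
$$
\|\chi_\Delta(H)\xi\|+\e\|\chi_{\R\setminus\Delta}(H)(H-E)^{-1}\xi\|\lesssim\e\|R(E+i\e)\xi\|\lesssim|\xi|_{E,t}.
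$$
For the converse, let $\ell=L(E,t/s)$. Take a solution with $\|u\|_{\Lambda_\ell}=1$ and $|\langle\xi,u\rangle|=|\xi|_{E,t/s}$. Truncate it by Lemma~\ref{cut} on the two components of $\Lambda_{3\ell}\setminus\Lambda_\ell$. By \eqref{scal}, the result satisfies $\|\tilde u\|\lesssim1$ and $\|(H-E)\tilde u\|\lesssim s\e$. Splitting $\xi$ into its spectral parts in and outside $\Delta$, we get
$$
s^{1-\tau}|\xi|_{E,t}\lesssim|\langle\xi,\tilde u\rangle|\lesssim\|\chi_\Delta(H)\xi\|+s|\xi|_{E,t}.
$$
For a small fixed $s$, the last term is absorbed.
\end{proof}

Now let $t\ge2$ and $E'\in\Sigma\cap\Delta(E,\e)$. Each of $\Delta(E,\e)$ and $\Delta(E',\e)$ lies in the double of the other. So Proposition~\ref{meas} and \eqref{dual} give, for $0<s\le1$,
\begin{equation}\label{local}
s^{1-\tau}\|\chi_{\Delta(E,\e)}(H)\xi\|\lesssim\|\chi_{\Delta(E',s\e)}(H)\xi\|\lesssim s^\tau\|\chi_{\Delta(E,\e)}(H)\xi\| .
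\end{equation}
Finally, let $\E$ be a maximal $\e$-separated subset of $\Sigma$. Then
\begin{equation}\label{net}
\int L(E,t)^p\,d\mu(E)\asymp\sum_{E\in\E}L(E,t)^p\mu(\Delta(E,\e)).
\end{equation}

\section{Proof of Theorem~\ref{exact}: The Upper Bound}\label{sup}

For $1\le t\le6$, all quantities in Theorem~\ref{exact} are comparable to one, so let $t\ge6$. The first estimate does not use (D). Its proof combines a contour integral, as in \cite{DT3}, with the hole-filling argument of elliptic regularity.

Let $U$ be the open $\e$-neighborhood of $\Sigma$ in $\R$. Let $\Gamma$ consist of the boundaries of the rectangles $U_j\times(-\e,\e)$, where $U_j$ runs over the components of $U$. On $\Gamma$ we have $\e\le\dist(z,\Sigma)\le\sqrt2\e$. The length of $\Gamma$ in a disk of radius $r\ge\e$ is $O(r)$. Hence, by the spectral theorem,
\begin{equation}\label{sieve}
\e\int_\Gamma\|R(\bar z)f\|^2\,|dz|\lesssim\|f\|^2 .
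\end{equation}
Assign to each $z\in\Gamma$ a point $E_z\in\E$ with $|z-E_z|\le3\e$. Let $m(E,\ell)$ be the least $m\ge2$ such that $w_I(E)\ge t/6$ for all intervals $I\subset\Lambda_{4\ell}$ of length $m$.

\begin{prop}\label{upper}
For any bounded potential and any $\ell\in\Z_+$,
$$
\sum_{n\notin\Lambda_{4\ell}}|\psi_t(n)|^2\le C\e\int_\Gamma e^{-c\ell/m(E_z,\ell)}\|R(z)\delta_1\|^2\,|dz|,
$$
where $C,c>0$ depend only on $\|V\|_\infty$.
\end{prop}

\begin{proof}
Fix $z\in\Gamma$, and write $E=E_z$ and $m=m(E,\ell)$. Let $I\subset\Lambda_{4\ell}$ have length $m$. Adding one site to an interval multiplies $w$ by a bounded factor. So $I$ contains an interval $I_0$ with $t\lesssim w_{I_0}(E)\le t/6$. By Lemma~\ref{pert}, $w_I(z)\ge w_{I_0}(z)\gtrsim t$.

Let $v=R(z)\delta_1$ and $I\subset[\ell+1,2\ell]$. Use Lemma~\ref{cut} to remove the part of $v$ to the left of $I$. Then $(H-z)\tilde v$ is supported in $I$, and
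$$
\sum_{n>\max I}|v(n)|^2\le\|\tilde v\|^2\le t^2\|(H-z)\tilde v\|^2\le C_1\|v\|_I^2 .
$$
Thus the mass to the right of $I$ is at most $C_1/(C_1+1)$ times the mass on and to the right of $I$. Iterate over $\lfloor\ell/m\rfloor$ disjoint intervals, and argue in the same way on the left. With $\varrho(z)=Ce^{-c\ell/m}$, this gives
$$
\|R(z)\delta_1\|_{\Z\setminus\Lambda_{2\ell}}\le\varrho(z)\|R(z)\delta_1\| .
$$
If $f$ vanishes on $\Lambda_{4\ell}$, then $R(\bar z)f$ solves the homogeneous equation there. Truncate it on $I$ and $1-I$, with $I\subset[2\ell+1,4\ell]$, keeping the middle part. The same iteration gives
$$
\|R(\bar z)f\|_{\Lambda_{2\ell}}\le\varrho(z)\|R(\bar z)f\| .
$$
Splitting the inner product into $\Lambda_{2\ell}$ and its complement, we obtain
$$
|\langle R(\bar z)f,R(z)\delta_1\rangle|\le2\varrho(z)\|R(\bar z)f\|\,\|R(z)\delta_1\| .
$$
Cauchy's formula for the derivative yields $\psi_t=\frac\e{2\pi}\oint_\Gamma e^{-itz}R(z)^2\delta_1\,dz$, and $|e^{-itz}|\le e$ on $\Gamma$. Pair this with $f$, apply the Cauchy--Schwarz inequality and \eqref{sieve}, and take the supremum over unit vectors $f$.
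\end{proof}

Now assume (D), and write $L=L(E,t)$. Let $\ell\ge L$. By \eqref{scal}, an interval $I\subset\Lambda_{4\ell}$ of length $m\ge2$ has $w_I(E)\gtrsim(m/\ell)^\zeta(\ell/L)^\eta\,t$. Therefore $\ell/m(E,\ell)\gtrsim(\ell/L)^{\eta/\zeta}$.

Lemma~\ref{div}(ii) and Proposition~\ref{meas} give $\e^2\|R(z)\delta_1\|^2\lesssim\mu(\Delta(E_z,\e))$. The part of $\Gamma$ assigned to a point of $\E$ has length $O(\e)$. Hence, for all $\ell$,
$$
\sum_{n\notin\Lambda_{4\ell}}|\psi_t(n)|^2\lesssim\sum_{E\in\E}\exp\big(-c\,(\ell/L(E,t))^{\eta/\zeta}\big)\,\mu(\Delta(E,\e)).
$$
Multiply by $\ell^p$, sum over $\ell=2^k$, and use \eqref{net}. This proves $\M_p(t)\lesssim\int L(E,t)^p\,d\mu$.

\section{Proof of Theorem~\ref{exact}: The Lower Bound}\label{slow}

The argument is modeled on Bernstein's inverse theorem in approximation theory. A vector supported well inside $\Lambda_{L(E,t)}$ is close to a polynomial of fixed degree in the energy window $\Delta(E,\e)$, whereas $\psi_t$ is not.

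Fix an integer $N$ with $\eta(N-1)\ge p$. For $E\in\Sigma$, write $\Delta=\Delta(E,\e)$ and $L=L(E,t)$, and define the seminorm
$$
[f]_E=\inf_{\xi_0,\dots,\xi_{N-1}\in\V}\Big\|\chi_\Delta(H)\Big(f-\sum_{j<N}(H-E)^j\xi_j\Big)\Big\| .
$$

\begin{lemma}\label{bern}
If $f$ is supported in $\Lambda_\ell$, then $[f]_E\lesssim\min\{1,\ell/L\}^p\,\e\|R(E+i\e)f\|$.
\end{lemma}

\begin{proof}
Let $z=E+i\e$. We always have $[f]_E\le\|\chi_\Delta(H)f\|\le\sqrt2\e\|R(z)f\|$, so assume $\ell\le L$. Applying Lemma~\ref{div}(i) $N$ times gives
$$
f=\sum_{j<N}(H-E)^j\xi_j+(H-E)^N(\K_E^*)^Nf,
$$
and hence $[f]_E\le(\e w_\ell)^{N-1}\e\|\K_E^*f\|$. Since $\e w_\ell\lesssim(\ell/L)^\eta$, it suffices to show that $\|\K_E^*f\|\lesssim\|R(z)f\|$.

Let $g$ be a unit vector supported in $\Lambda_\ell$, and let $v=\K_Eg$. Then $\|v\|_{\Lambda_{3\ell}}\le w_{3\ell}$, and $v$ solves \eqref{eve} outside $\Lambda_\ell$. Truncate $v$ on the two components of $\Lambda_{3\ell}\setminus\Lambda_\ell$. By \eqref{scal}, $\|\tilde v\|\lesssim w_\ell\le t$ and $\|(H-E)\tilde v\|\lesssim1$. Therefore
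$$
|\langle\K_E^*f,g\rangle|=|\langle f,\tilde v\rangle|=|\langle R(z)f,(H-\bar z)\tilde v\rangle|\lesssim\|R(z)f\| .\qedhere
$$
\end{proof}

\begin{lemma}\label{nondeg}
We have $[\psi_t]_E^2\gtrsim\mu(\Delta)$.
\end{lemma}

\begin{proof}
By \eqref{local}, $\mu(\Delta(E,\e/2))\gtrsim\mu(\Delta)>0$. On the other hand, $N$ intervals of radius $s_0\e$ centered in $\Sigma\cap\Delta$ have total measure $\lesssim Ns_0^{2\tau}\mu(\Delta)$. So for a small fixed $s_0$ there are points $E_0,\dots,E_N\in\Sigma\cap\Delta(E,\e/2)$ at mutual distances at least $s_0\e$.

Give $\V$ the norm $|\xi|_\Delta=\|\chi_\Delta(H)\xi\|$. For $\xi_0,\dots,\xi_{N-1}\in\V$, set
$$
h(x)=e^{-itx}\delta_1-\sum_{j<N}(x-E)^j\xi_j,\qquad S=|\delta_1|_\Delta+\sum_{j<N}\e^j|\xi_j|_\Delta .
$$
Take the $N$-th divided difference of $h$ at the points $E_i$, in the variable $y=t(x-E)\in(-\frac12,\frac12)$. The polynomial drops out. By the Hermite--Genocchi formula, what remains is $\delta_1$ times a number of modulus at least $\cos(1/2)/N!$. Thus $|\delta_1|_\Delta\lesssim\max_i|h(E_i)|_\Delta$. Lagrange interpolation gives the same bound for each $\e^j|\xi_j|_\Delta$. Hence $|h(E_i)|_\Delta\gtrsim S$ for some $i$.

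Let $\phi=\psi_t-\sum_{j<N}(H-E)^j\xi_j$ and $\Delta'=\Delta(E_i,s\e)\subset\Delta$, where $s\le1/2$. On $\Delta'$, the function $e^{-itx}$ varies by $O(s)$ and $(x-E)^j$ varies by $O(s\e^j)$. So $\|\chi_{\Delta'}(H)(\phi-h(E_i))\|\lesssim sS$. By \eqref{local},
$$
\|\chi_\Delta(H)\phi\|\ge\|\chi_{\Delta'}(H)\phi\|\ge(cs^{1-\tau}-Cs)S .
$$
Fix $s$ small, and note that $S\ge\mu(\Delta)^{1/2}$.
\end{proof}

To finish, write $\psi_t=\sum_{k\ge0}f_k$, where $f_0$ is the restriction of $\psi_t$ to $\Lambda_1$ and $f_k$ is its restriction to $\Lambda_{2^k}\setminus\Lambda_{2^{k-1}}$. Lemmas~\ref{bern} and \ref{nondeg} give
$$
L^{p/2}\mu(\Delta)^{1/2}\lesssim\sum_k\min\Big\{\frac{2^k}L,\frac L{2^k}\Big\}^{p/2}\,2^{kp/2}\,\e\|R(E+i\e)f_k\| .
$$
By the Cauchy--Schwarz inequality, $L^p\mu(\Delta)\lesssim\sum_k2^{kp}\e^2\|R(E+i\e)f_k\|^2$. Now sum over $E\in\E$. Since $\sum_{E\in\E}\e^2/((x-E)^2+\e^2)$ is bounded uniformly in $x$, \eqref{net} yields
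$$
\int L(E,t)^p\,d\mu(E)\lesssim\sum_k2^{kp}\|f_k\|^2\asymp\M_p(t).
$$
The statement about $\langle\M_p\rangle$ follows from the two-sided estimate for $\M_p$, the monotonicity of $L(E,t)$ in $t$, and \eqref{Lscal}. This proves Theorem~\ref{exact}.\qed

\section{Application to Sturmian Potentials}\label{ssturm}

Define words over $\{0,\lambda\}$ by $s_0=0$, $s_1=0^{a_1-1}\lambda$, and $s_n=s_{n-1}^{a_n}s_{n-2}$. The word $s_n$ has length $q_n$. Let $M_n$ be the transfer matrix across it. We use three facts, valid for $n\ge3$; see \cite[Section~2]{DKL}, which draws on \cite{BIST,DL}.
\begin{itemize}
\item Each $V_\theta$ is a concatenation of tiles $s_n$ and $s_{n-1}$. Consecutive tiles $s_{n-1}$ are separated by $a_{n+1}$ or $a_{n+1}+1$ tiles $s_n$.
\item The word $s_{n-1}$ is a prefix of $s_n$, and $s_n$ is a prefix of $s_{n-1}s_n$.
\item For $E\in\Sigma$, the traces of $M_n$, $M_{n-1}$, and $M_{n-1}M_n$ are bounded by a constant that depends only on $\lambda$.
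\end{itemize}

The norms of the $M_n$ need not be bounded, but they become so in suitable bases.

\begin{lemma}\label{normal}
For $E\in\Sigma$ there is $S_n\in SL(2,\R)$ such that $A=S_nM_nS_n^{-1}$ and $B=S_nM_{n-1}S_n^{-1}$ lie in the compact set
$$
\mathcal X=\{(A,B)\in SL(2,\R)^2:\|A\|,\|B\|\le C_\lambda,\ \det(AB-BA)=-\lambda^2\}.
$$
\end{lemma}

\begin{proof}
The determinant of $M_nM_{n-1}-M_{n-1}M_n$ equals $-\lambda^2$ for $n=1$. It is preserved by the recursion $M_n=M_{n-2}M_{n-1}^{a_n}$. So we may conjugate to make $AB-BA=\operatorname{diag}(\lambda,-\lambda)$. As the products of $AB-BA$ with $A$ and with $B$ have trace zero,
$$
A=\begin{pmatrix}a&b\\c&a\end{pmatrix},\qquad B=\begin{pmatrix}a'&b'\\c'&a'\end{pmatrix}.
$$
Here $a$ and $a'$ are bounded, and
$$
bc=a^2-1,\quad b'c'=a'^2-1,\quad bc'+b'c=\tr AB-2aa',\quad bc'-b'c=\lambda .
$$
Thus all four products are bounded, and $(b,b')\ne0$. After a diagonal conjugation, $\max\{|b|,|b'|\}=1$, and then $c$ and $c'$ are bounded.
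\end{proof}

A pair in $\mathcal X$ has no common eigenvector, since $AB-BA$ would annihilate it. By compactness, for all unit vectors $e,y\in\R^2$,
\begin{equation}\label{irr}
|e\cdot y|+|e\cdot Ay|+|e\cdot BAy|\gtrsim1 .
\end{equation}

For a real solution $u$, put $y_x=S_n(u(x+1),u(x))^T$. If the word $s_n$ begins at $x+1$, then $\|u\|^2_{[x+1,x+q_n]}=G_n(y_x)$, where $G_n$ is a quadratic form that depends on $E$ but not on $x$ or $\theta$. Let $g_n$ be its largest eigenvalue. We record three consequences, with constants depending only on $\lambda$.
\begin{enumerate}
\item Crossing a tile replaces $y_x$ by $Ay_x$ or $By_x$, so it changes $|y_x|$ by a bounded factor.
\item The mass $\|u\|^2$ on a tile that begins at $x+1$ is at most $g_n|y_x|^2$.
\item The mass on three consecutive tiles $s_ns_{n-1}s_n$ that begin at $x+1$ is $\gtrsim g_n|y_x|^2$.
\end{enumerate}
For (3), note that the word $s_n$ begins at the start of each of the three tiles. So the mass is at least $\frac13(G_n(y_x)+G_n(Ay_x)+G_n(BAy_x))$. Now apply \eqref{irr} with $e$ the top eigenvector of $G_n$.

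\begin{proof}[Proof of Theorem~\ref{sturm}(i)]
Let $a_n\le a_*$ for all $n$, and let $I,I'$ be adjacent intervals of equal length. Suppose that
$$
(a_*+6)q_n\le|I|<(a_*+6)q_{n+1},\qquad n\ge3 .
$$
Then each of $I$ and $I'$ contains three consecutive tiles $s_ns_{n-1}s_n$, and $I\cup I'$ meets a bounded number of tiles. By (1)--(3), for any tile boundary $x$ in $I\cup I'$,
\begin{equation}\label{mass}
\|u\|_I^2\asymp g_n|y_x|^2\asymp\|u\|_{I'}^2 .
\end{equation}
The remaining intervals have bounded length, and for them the comparison follows from the boundedness of $V$. This proves (D), uniformly in $\theta$.

Taking determinants in \eqref{mass} gives $w_I(E)\asymp g_n(E)$, whatever the position of $I$ and the phase. So the scales $L(E,t)$ for different phases are comparable. Let $L$ be the one for $\theta=0$.

For $j\in\Lambda_L$, apply Proposition~\ref{meas} to the shifted potential. With \eqref{scal}, this gives
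$$
\|\chi_{\Delta(E,\e)}(H_\theta)\delta_j\|^2\asymp\sup_u|u(j)|^2/\|u\|^2_{\Lambda_L}.
$$
The right side is a diagonal entry of the orthogonal projection of $\ell^2(\Lambda_L)$ onto the space of solutions. Its sum over $j$ is therefore $2$. For each $j$, the $\theta$-average of the left side is $\nu(\Delta(E,\e))$. Hence
\begin{equation}\label{dos}
\nu(\Delta(E,1/t))\asymp1/L(E,t),\qquad E\in\Sigma,
\end{equation}
and Theorem~\ref{exact} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sturm}(ii)]
Here (D) is not available, but we may lose factors $t^{o(1)}$. Write $f\approx g$ if $f/g=t^{o(1)}$ uniformly in $E\in\Sigma$.

\textit{The length scale.} Let $\LL=\LL(E,t)$ be the largest $\ell$ such that $w_I(E)\le t/6$ for all phases and all intervals of length $\ell$. By \eqref{lagr}, $\LL\le t^2$. If $q_n\le\ell<q_{n+1}$, then each word of length $\ell$ in the potentials occurs in every window of length $3q_{n+1}$ \cite{MH}. By the Roth condition, there is thus $m=m(E,t)\approx\LL$ such that $w_I(E)>t/6$ for all phases and all $I$ of length $m$. Superadditivity of $w_I^2$ gives
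\begin{equation}\label{Lroth}
\LL(E,t)\le\LL(E,t')\le\lceil(t'/t)^2\rceil\,m(E,t),\qquad t'\ge t.
\end{equation}
Together with Lemma~\ref{pert}, this shows that $\LL(E',t)\approx\LL(E,t)$ for $E'\in\Sigma\cap\Delta(E,\e)$.

\textit{The density of states.} Apply Lemma~\ref{div}(ii), after translation, to each $\delta_j$ with $j$ in a fixed interval of length $\LL$. Sum over $j$ and average over $\theta$, as in the proof of \eqref{dos}. For $z$ as in that lemma, we get
\begin{equation}\label{resroth}
\e^2\int_0^1\|(H_\theta-z)^{-1}\delta_1\|^2\,d\theta\lesssim1/\LL .
\end{equation}
In particular, $\nu(\Delta(E,\e))\lesssim1/\LL$.

For the converse, take the least $n\ge3$ with $q_{n-1}\ge m$, so that $q_{n+1}\approx\LL$. Consider three consecutive tiles $s_ns_{n-1}s_n$, and truncate a nonzero solution on the two neighboring tiles. By Lemma~\ref{cut} and (1)--(3), $\|(H-E)\tilde u\|\le C_1\e\|\tilde u\|$. Both $\tilde u$ and $(H-E)\tilde u$ are supported on these five tiles. Disjoint groups of this kind occur with density $\gtrsim1/q_{n+1}$, and the inequality persists on the span of the corresponding vectors. Counting eigenvalues in large boxes gives $\nu([E-C_1\e,E+C_1\e])\gtrsim1/q_{n+1}$. Replacing $t$ by $2C_1t$ and using \eqref{Lroth}, we conclude that
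\begin{equation}\label{dosroth}
\nu(\Delta(E,1/t))\approx1/\LL(E,t).
\end{equation}

\textit{The moments.} Proposition~\ref{upper}, \eqref{resroth}, and \eqref{dosroth} give
$$
\int_0^1\M_p^\theta(t)\,d\theta\lesssim\sum_{E\in\E}\frac{m(E,t)^p}{\LL(E,t)}\approx\int\LL(E,t)^p\,d\nu(E).
$$
By \eqref{Lroth}, the time average obeys the same upper bound, up to $t^{o(1)}$.

For the lower bound we use \cite[Lemma~3.1]{DKL}, which holds for all phases and on both half-lines; see the end of Section~2 there. It states that $\sum_{j=1}^{q_n}(|u(j)|^2+|u(j-1)|^2)$ grows by at least a fixed factor greater than one when $n$ increases by $8$. Hence \eqref{iter} holds on $\Sigma$ with $L'=L^{1-o(1)}$. Then \eqref{outside} gives, for large $L$,
$$
\langle\M_p^\theta\rangle(T)\ge\tfrac14L^{p-o(1)}\,\mu_\theta\{E\in\Sigma:\LL(E,T)\ge L\}.
$$
Only $O(\log T)$ dyadic values of $L$ matter, so $\langle\M_p^\theta\rangle(T)\ge T^{-o(1)}\int\LL(E,T)^p\,d\mu_\theta$. Averaging over $\theta$ and using \eqref{dosroth} finishes the proof.
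\end{proof}

\section{The Fibonacci Hamiltonian}\label{sfib}

Let $\omega=1/\varphi$. Then $q_k\asymp\varphi^k$, $M_{k+1}=M_{k-1}M_k$, and $V_0$ equals $s_k$ on $[1,q_k]$. Put $x_k=\frac12\tr M_k$ for $k\ge0$, $x_{-1}=1$, and $\xi_k=(x_k,x_{k-1},x_{k-2})$. Then $\xi_{k+1}=\T\xi_k$, and $\xi_1(E)=(\frac{E-\lambda}2,\frac E2,1)$ traces out a line in $\mathcal S$. For $E\in\Sigma$, we have $\min\{|x_k|,|x_{k+1}|\}\le1$ \cite{Su}.

A one-sided comparison between derivatives of traces and norms of solutions is used in \cite{KKL}. We need a two-sided one.

\begin{lemma}\label{deriv}
For $E\in\Sigma$, we have $w_{q_k}(E)\asymp g_k(E)\asymp|\xi_k'(E)|$.
\end{lemma}

\begin{proof}
By \eqref{scal} and \eqref{mass}, $G_k(y)\asymp g_k|y|^2$ and $w_{q_k}\asymp g_k\asymp g_{k+1}$. Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Differentiating the product of one-step matrices gives $M_k'=M_kJ\mathcal G$, where $\mathcal G$ is the matrix of the form $\|u\|^2_{[1,q_k]}$ in the variables $(u(1),u(0))$. Conjugating by $S_k$, we get $2x_k'=\tr(AJG_k)$, so $|x_k'|\lesssim g_k$.

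The symmetric part of $AJ$ has determinant $1-x_k^2$, so it is semidefinite when $|x_k|\le1$. It vanishes only for scalar $A$, so its norm is bounded below on $\mathcal X$. Thus $|x_k'|\gtrsim g_k$ if $|x_k|\le1$. This condition holds for at least one of any two consecutive indices.
\end{proof}

Next we define $\Psi$. Given $(x,y,z)\in\mathcal S$, choose $A,B\in SL(2,\R)$ such that $A$, $B$, and $AB^{-1}$ have half-traces $x$, $y$, and $z$. The normal form in the proof of Lemma~\ref{normal} shows that such a pair exists, is unique up to conjugation, and can locally be chosen analytically. The commutator $BAB^{-1}A^{-1}$ has trace $2+\lambda^2$. Use a basis in which it equals $\operatorname{diag}(r,r^{-1})$ with $r>1$, and set
\begin{equation}\label{Psi}
h=\frac12\log\frac{(BA)_{12}^2+A_{12}^2}{A_{12}^2+B_{12}^2},\quad
h^*=\frac12\log\frac{(BA)_{21}^2+A_{21}^2}{A_{21}^2+B_{21}^2},\quad\Psi=h+h^*\circ\T .
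\end{equation}
The numerators and denominators are nonzero because $A$ and $B$ have no common eigenvector. The ratios are unchanged by the remaining diagonal conjugations.

\begin{proof}[Proof of Theorem~\ref{fib}]
The set $\Omega$ is a transitive, locally maximal hyperbolic set \cite{C}. An energy lies in $\Sigma$ exactly when $\xi_1(E)\in W^s(\Omega)$, and the line $\xi_1$ is transversal to $W^s(\Omega)$ for every $\lambda>0$ \cite[Section~1.4 and Theorem~1.5]{DGY}. A Markov partition and the stable holonomy therefore give nested partitions $\mathcal P_k$ of $\Sigma$ into cylinders with disjoint convex hulls. We use two standard properties of these cylinders \cite{B,PT}. First, for $E\in Z\in\mathcal P_k$,
$$
\operatorname{diam}Z\asymp|\xi_k'(E)|^{-1}\asymp\exp\sum_{j<k}\Phi(\xi_j(E)).
$$
Second, if $f$ is H\"older continuous and $P(f)=0$, there is a finite Gibbs measure on $\Sigma$ that gives $Z$ a mass $\asymp\exp\sum_{j<k}f(\xi_j(E))$. Here functions on $\Omega$ are extended H\"older continuously to $\mathcal S$. The choice of extension affects the sums by $O(1)$.

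Let $\mathcal Z_t$ be the partition of $\Sigma$ into the maximal cylinders of diameter at most $1/t$. For $Z\in\mathcal Z_t$, let $k=k_Z$ be its level, and pick $E_Z\in Z$. By Lemma~\ref{deriv}, $g_k\asymp t$ and $L(E,t)\asymp\varphi^k$ on $Z$. An interval of length $1/t$ meets a bounded number of these cylinders. So Theorem~\ref{exact} and \eqref{local} give
\begin{equation}\label{cyl}
\M_p^\theta(t)\asymp\sum_{Z\in\mathcal Z_t}\varphi^{pk_Z}\mu_\theta(\Delta(E_Z,1/t)).
\end{equation}

\textit{The phase average.} By \eqref{dos}, the $\theta$-average of \eqref{cyl} is $\asymp\sum_Z\varphi^{(p-1)k_Z}$. The function $\bar\beta\Phi+(p-1)\log\varphi$ has pressure zero. Its Gibbs measure gives $Z$ a mass $\asymp t^{-\bar\beta}\varphi^{(p-1)k_Z}$. Summing over $Z$ proves the first claim.

\textit{The phase $\theta=0$.} The commutators $\mathcal C_k=M_{k-1}M_kM_{k-1}^{-1}M_k^{-1}$ satisfy $\mathcal C_{k+1}=\mathcal C_k^{-1}$. Let $e_\pm$ be unit eigenvectors of $\mathcal C_1$ for the eigenvalues $r^{\pm1}$, and let $u_\pm$ be the solutions with $(u_\pm(1),u_\pm(0))^T=e_\pm$. Since $(\mathcal C_1)_{12}=\lambda(1+\lambda E-E^2)$, the values $u_\pm(1)$ vanish for at most two energies.

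Write $M_k$ and $M_{k-1}$ in the basis $e_+,e_-$. Let $b_k$ be the Euclidean norm of the pair of their $(1,2)$ entries, and let $c_k$ be that of their $(2,1)$ entries. By \eqref{Psi}, $\log(b_{k+1}/b_k)$ equals $h(\xi_k)$ for odd $k$ and $h^*(\xi_k)$ for even $k$. For $c_k$, the parities are exchanged. Hence
\begin{equation}\label{birk}
\log b_k=\sum_{j<k,\ j\text{ odd}}\Psi(\xi_j)+O(1),\qquad\log c_k=\sum_{j<k,\ j\text{ even}}\Psi(\xi_j)+O(1).
\end{equation}

The matrix $S_k\mathcal C_kS_k^{-1}$ is bounded and has eigenvalues $r^{\pm1}$. So the angle between $S_ke_+$ and $S_ke_-$ is bounded below, and $|S_ke_+||S_ke_-|\asymp1$. In the basis of unit vectors along $S_ke_\pm$, the pair $(A,B)$ of Lemma~\ref{normal} is bounded. Its two $(1,2)$ entries cannot both be small, nor can its two $(2,1)$ entries, because $\det(AB-BA)=-\lambda^2$. It follows that
$$
b_k\asymp|S_ke_+|^{-2},\qquad c_k\asymp|S_ke_-|^{-2}.
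$$
Since $\|u\|^2_{\Lambda_{q_k}}\asymp g_k|S_k(u(1),u(0))^T|^2$, Proposition~\ref{meas} now gives
$$
\mu_0(\Delta(E_Z,1/t))\asymp t^{-1}\big(u_+(1)^2\,b_k+u_-(1)^2\,c_k\big),\qquad k=k_Z .
$$

Let $f=(1+\beta_0)(\Phi+\Phi\circ\T)+\Psi+2p\log\varphi$, so that $P_2(f)=0$. By \eqref{birk}, the quantities $t^{-1-\beta_0}\varphi^{pk}b_k$ and $t^{-1-\beta_0}\varphi^{pk}c_k$ are comparable to the exponentials of the Birkhoff sums of $f$ under $\T^2$, started at $\xi_1$ and at $\xi_2$ respectively. If $\T^2|_\Omega$ is transitive, each is comparable to a Gibbs measure of $Z$. Otherwise $\Omega$ would split into two $\T^2$-transitive pieces exchanged by $\T$. On a given cylinder of high level, one of the two quantities would then be comparable to a Gibbs measure, and the other would be bounded by one.

In either case, \eqref{cyl} gives $\M_p^0(t)\lesssim t^{\beta_0}$. For the reverse inequality, restrict the sum in \eqref{cyl} to a fixed cylinder on which $u_+(1)$ and $u_-(1)$ are bounded away from zero.
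\end{proof}

\end{document}
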